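\documentclass[reqno,11pt,letterpaper,oneside]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Densest small subgraphs and final size\\[1mm] of the $H$-free process}

\vspace{6mm}
\small
\begin{minipage}{0.85\linewidth}
\textsc{Abstract.}
Let $H$ be a strictly $2$-balanced graph with $2$-density $d_2(H)$, and let $G^*$ be the final graph of the $H$-free process on $n$ vertices.
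For every fixed $0<d<1/d_2(H)$ we prove that, with high probability, the largest ratio of edges to vertices in a subgraph of $G^*$ with at most $n^d$ vertices is $(1-d)/(1/d_2(H)-d)+o(1)$.
This gives the optimal constants and the optimal range in a theorem of Warnke, and proves his conjecture on the fixed subgraphs of $G^*$.
We also determine all degrees of $G^*$, and hence its number of edges, up to a factor $1+o(1)$.
The conjecture and the asymptotic number of edges were previously known for the triangle.
\end{minipage}
\end{center}
\normalsize

\section{Introduction}
Order the pairs of an $n$-element set at random, and accept each pair in turn unless it forms a copy of a fixed graph $H$ with pairs accepted earlier.
This is the \emph{$H$-free process}, whose study goes back to Erd\H{o}s, Suen and Winkler~\cite{ESW}. We write $G^*$ for its final graph.
Throughout, $H$ is \emph{strictly $2$-balanced}: $v_H,e_H\ge3$, and every proper subgraph $K$ with $v_K\ge 3$ satisfies
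\[
\frac{e_K-1}{v_K-2}<\frac{e_H-1}{v_H-2}=:d_2(H).
\]
Two basic questions are how many edges $G^*$ has and which small graphs it contains.

Osthus and Taraz~\cite{OT} answered the first up to logarithmic factors.
Bohman and Keevash~\cite{BK1} analysed an initial segment of the process and deduced that whp\footnote{Here \emph{whp} (with high probability) means with probability tending to $1$ as $n\to\infty$.} all degrees are $\Omega(n^{1-1/d_2(H)}(\log n)^{1/(e_H-1)})$.
Upper bounds of the same order were found for the triangle~\cite{Bohman}, for $K_4$~\cite{WarnkeK4,Wolfovitz} and for cycles~\cite{Picollelli,WarnkeCl}, and a recent preprint of He~\cite{He} gives one for every $H$.
For the triangle the leading constant is known as well. Bohman and Keevash~\cite{BK2} and Fiz Pontiveros, Griffiths and Morris~\cite{FGM} obtained it by following that process almost to its end.

As for the second question, every fixed $H$-free graph $F$ whose \emph{maximum density} $m(F):=\max\{e_J/v_J: J\subseteq F,\ v_J\ge1\}$ is at most $d_2(H)$ whp appears already in the initial segment~\cite{BK1}.
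Excluding a graph is harder, since its edges might arrive late.
Gerke and Makai~\cite{GM} excluded all sufficiently dense fixed graphs from the triangle-free process, and Warnke proved the following general statement, in which $e(A)$ counts the edges of $G^*$ inside $A$.

\begin{theorem}\label{thm:warnke}{\normalfont\cite{Warnke}}
There are $c,d>0$, depending on $H$, such that whp every non-empty set $A$ of at most $n^d$ vertices satisfies $e(A)<c|A|$.
\end{theorem}

In that proof $c$ is large and $d$ is small. Warnke conjectured that for fixed $F$ the condition $m(F)>d_2(H)$ already suffices to exclude $F$. For the triangle this was confirmed in~\cite{BK2}.

\subsection{Main results}
We determine the best constant $c$ in Theorem~\ref{thm:warnke} for every $d$.

\begin{theorem}\label{thm:main}
Let $H$ be strictly $2$-balanced and fix $0<d<1/d_2(H)$. Then whp the final graph of the $H$-free process satisfies
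\[
\max_{1\le|A|\le n^d}\frac{e(A)}{|A|}=c(d)+o(1),\qquad\text{where}\quad c(d):=\frac{1-d}{1/d_2(H)-d}.
\]
\end{theorem}

Since $c(d)\to\infty$ as $d\uparrow 1/d_2(H)$, no constant works for $d\ge 1/d_2(H)$.
Since $c(d)\to d_2(H)$ as $d\downarrow0$, Warnke's conjecture follows, even for graphs of polynomial size.

\begin{corollary}\label{cor:main}
Let $H$ be strictly $2$-balanced, $c>d_2(H)$ and $0<d<\frac{c-d_2(H)}{(c-1)d_2(H)}$. Then whp $G^*$ has no subgraph $F$ with $v_F\le n^d$ and $m(F)\ge c$. In particular, a fixed graph $F$ with $m(F)>d_2(H)$ whp does not appear in $G^*$.\qed
\end{corollary}

Together with~\cite{BK1}, this settles the second question for all fixed graphs. Our method also answers the first question asymptotically.

\begin{theorem}\label{thm:degrees}
Let $H$ be strictly $2$-balanced, with $\aut(H)$ automorphisms, and put
\[
\rho:=\left(\frac{\aut(H)\log n}{2e_H\,d_2(H)}\right)^{1/(e_H-1)}n^{-1/d_2(H)}.
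\]
Then whp every vertex of $G^*$ has degree $(1+o(1))\rho n$. Hence $G^*$ has $(1+o(1))\rho\binom n2$ edges.
\end{theorem}

For example, the $K_4$-free process ends with $(\frac12+o(1))(\frac45\log n)^{1/5}n^{8/5}$ edges. For the triangle we recover the constant $1/(2\sqrt2)$ of~\cite{BK2,FGM}.
For sets of intermediate size our results are less precise. Averaging Theorem~\ref{thm:main} over subsets gives $e(A)\le n^{o(1)}\rho|A|^2$ whenever $|A|\ge n^{1/d_2(H)}$, but we do not prove the following.

\begin{conjecture}
For fixed $d>1/d_2(H)$, whp $e(A)=(1+o(1))\rho\binom{|A|}2$ for all $A$ with $|A|\ge n^d$.
\end{conjecture}

Our strategy is to follow the process until the pairs that can still be added outnumber the edges by a factor of at most $n^\eps$, for arbitrarily small $\eps$.
Only $e_H-1$ variables per pair are tracked.
While they are accurate, the argument of~\cite{Warnke}, which counts the choices that would close a prescribed pair, bounds the probability of any small configuration. High moments then give upper bounds on subgraph counts. He~\cite{He} uses this combination in the initial segment.
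We show that these upper bounds alone force the equations for the errors to be stable, which closes the loop.

The mechanism behind the stability has three parts: mixing along chains of copies, interpolation from $\ell^2$ to a high norm, and the special form of the operator that averages over stars. It appears in recent work on removal processes by Keevash~\cite{Keevash}; see also~\cite{OpenAI}.
There it is applied to a single graph supplied by an earlier analysis. Here the operators change with time, and the estimate is what makes the tracking possible.
The union bound over neighbourhoods in the proof of Theorem~\ref{thm:degrees} is modelled on the triangle case~\cite{BK2}; see also~\cite{OT,He}.
We do not rely on any earlier result about the process.

\section{Preliminaries}
Implicit constants may depend on $H$ and on all fixed parameters, and $n$ is always large.

\subsection{Constants, functions and parameters}
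Put $r:=e_H$, $k:=r-1\ge2$ and $\alpha:=1/d_2(H)=(v_H-2)/k$.
A \emph{copy} always means a copy of $H$.
Every pair lies in $D=(2r/\aut(H)+o(1))n^{v_H-2}$ copies in $K_n$. Define
\[
p:=D^{-1/k}=\Theta(n^{-\alpha}),\qquad L:=(\log n)^{1/k},
\]
\[
q(t):=e^{-t^k},\qquad y(t):=q(t)/p,\qquad \sigma(t):=kt^{k-1},
\]
so that $y'=-\sigma y$. The letters $\eps$ and $\gamma$ denote constants in $(0,1/k)$. We define $t_\eps$ by $y(t_\eps)=n^\eps$. Thus $t_\eps^k=(\alpha-\eps)\log n+O(1)$.

The \emph{weight} of a graph $K$ is $w(K):=v_K-\alpha e_K$. Weights are multiples of $1/k$, and $w(K\cup K')+w(K\cap K')=w(K)+w(K')$. Here unions and intersections apply to both vertices and edges, and a pair is regarded as a graph with two vertices and one edge.
Both $H$ and a single edge have weight $2-\alpha$, and strict balance gives
\begin{equation}\label{eq:gap}
w(K)\ge2-\alpha+1/k\quad\text{for every other $K\subseteq H$ with $v_K\ge2$.}
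\end{equation}
Two edges of $H$ must meet, since otherwise two disjoint edges would violate strict balance. Hence $\alpha<1$, so $\alpha\le1-1/k$ and $t_\eps\le L$.
Moreover $H$ is $2$-connected, because a union of two subgraphs, each on at least two vertices, with at most one common vertex has weight at least $3-2\alpha>w(H)$.

Let $Z$ always denote a set of at most one vertex. Fix a pair $e\supseteq Z$. Among the $kD$ choices of a copy $h\ni e$ and another edge $f$ of $h$, let $a_Z$ be the proportion with $e\cap f=Z$. Writing $d_x$ for the degrees of $H$, we have
\[
a_{\{u\}}=a:=\frac{1}{2rk}\sum_{x\in V(H)}d_x(d_x-1),\qquad a_\emptyset=1-2a.
\]
As $H-x$ is connected, $r-d_x\ge v_H-2$, that is, $d_x-1\le k(1-\alpha)$. Therefore
\begin{equation}\label{eq:a}
a\le1-\alpha.
\end{equation}

\subsection{Terminology and notation}
We work in continuous time. The pairs of $[n]$ have independent \emph{birth times} with hazard rate $1/y(t)$, and each is added at birth unless this creates a copy.
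Let $E(t)$ be the edge set at time $t$. Let $O(t)$ be the set of \emph{open} pairs, the non-edges whose addition creates no copy.
Thus every open pair is added at rate $1/y(t)$, the set $O(t)$ decreases, and
\[
G^*\subseteq\Gamma_\eps:=E(t_\eps)\cup O(t_\eps).
\]
We often omit $t$. Put $O_Z:=\{e\in O:Z\subseteq e\}$ and $O_u:=O_{\{u\}}$.

A copy in $K_n$ has \emph{type $j$} if $j+1$ of its pairs are open and the others are in $E$.
A copy of type $1$ is a \emph{link}, and it \emph{joins} its two open pairs.
For $e\in O$ let $C_e$ be the set of pairs joined to $e$ by a link. Adding $f\ne e$ removes $e$ from $O$ exactly when $f\in C_e$.

A \emph{walk} of length $\ell$ is a sequence $e_0,h_1,e_1,\dots,h_\ell,e_\ell$ in which $e_{i-1}$ and $e_i$ are distinct edges of the copy $h_i$.
It is a \emph{link walk} if each $h_i$ is a link joining $e_{i-1}$ and $e_i$.
It is a \emph{chain} if $h_i\cap(e_0\cup h_1\cup\dots\cup h_{i-1})=e_{i-1}$ for all $i$.
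In a chain, $h_1\cup\dots\cup h_i$ and $h_{i+1}\cup\dots\cup h_\ell$ intersect exactly in $e_i$. In particular the reverse of a chain is a chain.

A \emph{pattern} is a fixed graph $K$ with a subgraph $R$, the \emph{root}, and a set of \emph{marked} edges outside $R$.
For $R\subseteq B\subseteq K$ let $j(B)$ be the number of marked edges in $B$.
The pattern is \emph{flat} if $w(B)\ge w(K)$ for all such $B$. It is \emph{thin} if, in addition, $w(B)>w(K)$ whenever $j(B)=0$.
It is \emph{$\eps$-safe} if $w(B)+\eps j(B)>w(R)$ for all $B\ne R$.

\subsection{Unions of copies}
\begin{lemma}\label{lem:glue}
Let a copy $h$ share an edge with a graph $B$.
\begin{itemize}
\item[(i)] We have $w(B\cup h)\le w(B)$, with equality only if $h\subseteq B$ or $B\cap h$ is a single edge.
\item[(ii)] If $B\cap h$ is a single edge, then every copy $h'\subseteq B\cup h$ equals $h$ or lies in $B$.
\end{itemize}
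\end{lemma}
\begin{proof}
Part (i) is \eqref{eq:gap} applied to $B\cap h$.
For (ii), let $e=B\cap h$. A counterexample $h'$ has a vertex outside $B$ and a vertex outside $h$, so by $2$-connectivity it contains both ends of $e$. Then $h'\cap B$ is a proper subgraph of $h'$ with at least three vertices, and
\[
w(h')=w(h'\cap B)+w((h'\cap h)\cup e)-w(e)\ge w(h'\cap B)>w(H),
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:thin}
Suppose that $K$ arises from $R$ by successively adding copies, each sharing an edge with the graph built so far. Then the pattern is flat. It is thin in each of the following cases.
\begin{itemize}
\item[(a)] $K=R\cup h$, the graph $R\cap h$ has at least three vertices, and some edge is marked.
\item[(b)] $K=R\cup h\cup h'$, where $h$ shares an edge with $R$, the copy $h'\ne h$ shares a marked edge $g$ with $h$, and some vertex of $h'$ outside $g$ lies in $R\cup h$.
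\item[(c)] $K$ is the union of a walk that is not a chain, and $R=e_0$. For odd $i$ the edge $e_i$ is marked and is not in $e_0\cup h_1\cup\dots\cup h_{i-1}$, and for even $i$ we have $h_i\ne h_{i-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Add the copies to $B$ one at a time. By Lemma~\ref{lem:glue}(i) the weight never increases, so the pattern is flat.
Now suppose that $j(B)=0$ and $w(B)=w(K)$. Then each copy either lies in the current graph or meets it in a single edge.

In (a) neither is possible.
In (b), $g\notin B$ forces $B\cap h$ to be a single edge, and the third vertex forces $h'\subseteq B\cup h$. This contradicts Lemma~\ref{lem:glue}(ii).
In (c), put $B_i=B\cup h_1\cup\dots\cup h_i$. For odd $i$ we have $e_i\notin B_{i-1}$, so $h_i\cap B_{i-1}=e_{i-1}$.
For even $i$ we have $h_i\ne h_{i-1}$ and $e_{i-1}\notin B_{i-2}$, so Lemma~\ref{lem:glue}(ii) gives $h_i\not\subseteq B_{i-1}$. Again $h_i\cap B_{i-1}=e_{i-1}$. Thus the walk is a chain, a contradiction.
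\end{proof}

\begin{lemma}\label{lem:chain}
Let $K$ be the union of a chain of even length $\ell\ge6/\eps$ with $e_{i-2}\cap e_i=Z$ for all even $i$. Let $R=e_0\cup e_\ell$, and suppose that the marked edges include all $e_i$ with $i$ odd. Then the pattern is $\eps$-safe, and $w(R)-w(K)=2-\alpha-|Z|$.
\end{lemma}
\begin{proof}
The last claim holds because $w(K)=2-\alpha$ and $e_0\cap e_\ell=Z$.
For any $e_0\subseteq B\subseteq K$ we have $w(B)=w(e_0)+\sum_i c_i$, where
\[
c_i:=w(B\cap h_i)-w(B\cap e_{i-1})=w((B\cap h_i)\cup e_{i-1})-w(e_{i-1}).
\]
Call $i$ \emph{idle} if $B\cap h_i\subseteq e_{i-1}$, and \emph{full} if $(B\cap h_i)\cup e_{i-1}=h_i$. In these cases $c_i=0$, and otherwise $c_i\ge1/k$ by \eqref{eq:gap}.
Group the indices into blocks $\{i-1,i\}$ with $i$ even, and call a block idle if both its indices are.
If $i-1$ is full, then $B$ contains the marked edge $e_{i-1}$.
If $i$ is full, then $B$ contains both ends of $e_{i-1}$, as $H$ has minimum degree at least two, so $i-1$ is not idle.
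Consequently
\begin{equation}\label{eq:blocks}
w(B)+\eps j(B)\ge w(e_0)+\eps\cdot\#\{\text{blocks that are not idle}\}.
\end{equation}
If all blocks are idle, then $B=e_0$.

Now let $R\subsetneq B\subseteq K$. If no block is idle, the right side of \eqref{eq:blocks} is at least $w(e_0)+3>w(R)$.
If the block $\{i-1,i\}$ is idle, then $B\cap e_i=e_{i-2}\cap e_i=Z$, and in particular $i<\ell$.
Cut the chain at $e_i$. This splits $B$ into $B'\supseteq e_0$ and $B''\supseteq e_\ell$ with $B'\cap B''=Z$.
The proof of \eqref{eq:blocks} applies to $B'$ in the first part and to $B''$ in the reverse of the second part. As $B\ne R$, some block in one of them is not idle. Hence $w(B)+\eps j(B)\ge2w(e_0)-|Z|+\eps>w(R)$.
\end{proof}

\subsection{Probabilistic tools}
We use Freedman's inequality~\cite{Freedman} in continuous time (see~\cite{vdG}). A martingale starting at $0$, with jumps of size at most $b$ and predictable quadratic variation at most $V$, ever reaches absolute value $x$ with probability at most $2\exp(-x^2/(2V+2bx))$.
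For a compensated sum of jumps one can take $V=bV'$, where $V'$ bounds the time integral of the sum of the absolute jump sizes weighted by their rates.

The next lemma is a version of the main argument of~\cite{Warnke}.

\begin{lemma}\label{lem:survive}
Let $S$ be a set of pairs, $\zeta$ a stopping time, and $\lambda_e$ $(e\in S)$ deterministic continuous functions. Suppose that for all $t<\zeta$,
\begin{equation}\label{eq:closers}
\Big|\bigcup_{e\in J}C_e\Big|-|J|\ge y(t)\sum_{e\in J}\lambda_e(t)\qquad\text{for all }J\subseteq S\cap O(t).
\end{equation}
Put $q_e(t)=\exp(-\int_0^t\lambda_e)$. For each $e\in S$ fix a time $s_e$ and one of the events $\{s_e\le\zeta,\ e\in O(s_e)\}$ and $\{e\in E(s_e\wedge\zeta)\}$.
The probability that all chosen events occur is at most the product of the factors $q_e(s_e)$ for events of the first kind and $\int_0^{s_e}q_e/y$ for events of the second kind.
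\end{lemma}
\begin{proof}
Condition on the birth times $u_e\le s_e$ of the pairs of the second kind. Their joint density is at most $\prod 1/y(u_e)$. Put $u_e=s_e$ for the first kind, and $J(t)=\{e\in S:u_e>t\}$.
The events require that $t<\zeta$ and $J(t)\subseteq O(t)$ whenever $J(t)\ne\emptyset$.
While this holds, no open pair outside $J(t)$ has a conditioned birth time. So by \eqref{eq:closers} some member of $J(t)$ is closed at rate at least $\sum_{e\in J(t)}\lambda_e(t)$.
The conditional probability of avoiding this is at most $\prod_e q_e(u_e)$. Now integrate over the birth times.
\end{proof}

Given sets of pairs $\cO,\cE$, a pattern, and an injection $V(R)\to[n]$, an \emph{extension} is an injection $V(K)\to[n]$ that extends it, maps the marked edges into $\cO$, and maps the other edges outside $R$ into $\cE$.

\begin{lemma}\label{lem:moments}
Let $\cO,\cE$ be random sets of pairs with $\PP[J\subseteq\cO,\,F\subseteq\cE]\le\hat q^{|J|}\hat p^{|F|}$ for all disjoint $J,F$ with $|J|+|F|\le(\log n)^3$. For a fixed pattern put
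\[
\mu_B:=n^{v_K-v_B}\,\hat p^{\,e_K-e_B}\,(\hat q/\hat p)^{j(K)-j(B)}.
\]
With probability $1-n^{-\omega(1)}$, every placement of the root has at most
$(1+o(1))\mu_R+n^{o(1)}\max_{B\ne R}\mu_B$ extensions.
\end{lemma}
\begin{proof}
Fix the placement, let $X$ count its extensions, and let $m=\lceil(\log n)^2\rceil$. Expand $\EE X^m$ over sequences of $m$ injections.
For each injection let $B$ consist of $R$ and of those vertices and edges whose images were used earlier in the sequence. Keep only the requirements on its edges outside $B$. The requirements kept concern distinct pairs.
Given the earlier injections and $B$, there are at most $(mv_K)^{v_B-v_R}n^{v_K-v_B}$ choices. Hence $\EE X^m\le\mu^m$, where $\mu=\mu_R+(mv_K)^{v_K}\sum_{B\ne R}\mu_B$.
By Markov's inequality, $X>(1+(\log n)^{-1/2})\mu$ has probability $n^{-\omega(1)}$. Take a union bound over the placements.
\end{proof}

Suppose that $\hat q=q(t)$, that $y=y(t)\ge n^\eps$, and that $\hat p=Cp$ with $C=C(n)\ge1$.
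Then $\mu_B=\Theta(n^{w(K)-w(B)}y^{j(K)-j(B)})$ up to a factor between $1$ and $C^{e_K-e_R}$. So the bound of Lemma~\ref{lem:moments} is at most
\begin{equation}\label{eq:count}
C^{e_K-e_R}\,n^{o(1)}\,y^{j(K)}\cdot
\begin{cases}
1&\text{for flat patterns,}\\
n^{-\eps}&\text{for thin patterns,}\\
n^{w(K)-w(R)}&\text{for $\eps$-safe patterns.}
\end{cases}
\end{equation}
If the pattern is $\eps$-safe and $C=n^{o(1)}$, the bound is $(1+o(1))\mu_R$. We call this the \emph{sharp bound}.
Each family of configurations counted below splits into boundedly many patterns, according to how its copies overlap.

\section{Following the process}\label{sec:track}
Fix $\eps\in(0,1/k)$ and put $\theta:=n^{-\eps/5}$, so that $y\ge\theta^{-5}$ on $[0,t_\eps]$.
For $e\in O$ and $1\le j\le k$ let $X_j(e)$ be the number of copies of type $j$ containing $e$, and put
\[
z_j(e):=\frac{X_j(e)}{y^j}-\binom kjt^{k-j}.
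\]
These errors vanish at $t=0$, and $X_1(e)=y(\sigma+z_1(e))$. We set $X_{k+1}=z_{k+1}=0$.

For $e,f\in O$, possibly equal, let $\Xi_j(e,f)$ count the copies $h\ni e$ of type $j$ for which some link $h'\ne h$ joins a pair $g\notin\{e,f\}$ of $h$ to $f$ or to a pair of $h$.
Consider the following conditions, for all $e,f\in O$ and $1\le j\le k$.
\begin{itemize}
\item[(T1)] $|z_j(e)|<\theta$.
\item[(T2)] If $e\ne f$ and $j\ge2$, fewer than $\theta^4y^{j-1}$ copies of type $j$ contain both $e$ and $f$.
\item[(T3)] $\Xi_j(e,f)<\theta^4y^j$.
\end{itemize}

\begin{theorem}\label{thm:track}
For every fixed $\eps\in(0,1/k)$, whp {\normalfont(T1)--(T3)} hold throughout $[0,t_\eps]$.
\end{theorem}

Let $\tau$ be the minimum of $t_\eps$ and the first time at which a condition fails. By right-continuity it suffices to prove that whp all three conditions hold at time $\tau$.
For $t<\tau$, condition (T3) with $j=1$ gives
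\begin{equation}\label{eq:C}
0\le X_1(e)-|C_e|\le\theta^4y,\qquad|C_e\cap C_f|\le\theta^4y\quad(e\ne f).
\end{equation}

\subsection{Subgraph counts}
\begin{lemma}\label{lem:counts}
For every fixed pattern, whp the bound of Lemma~\ref{lem:moments} holds simultaneously for all $t\le\tau$, with $\cO=O(t)$ and $\hat q=q(t)$, in each of the following settings:
\begin{itemize}
\item[(i)] $\cE=E(t)$ and $\hat p=p\max\{t,1\}$;
\item[(ii)] $\cE=\Gamma_\eps$ and $\hat p=2pn^\eps$, provided that $\tau=t_\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
By (T1), \eqref{eq:C} and inclusion--exclusion, every $S$ with $|S|\le(\log n)^3$ satisfies \eqref{eq:closers} with $\zeta=\tau$ and $\lambda_e=\sigma-3\theta$.
For $s\le L+1$ the two factors in Lemma~\ref{lem:survive} are then $(1+o(1))q(s)$ and $(1+o(1))ps$.

Cover $[0,t_\eps]$ by intervals $[s,s']$ of length $1/n$.
For (i), apply Lemma~\ref{lem:moments} to $O(s)$ and $E(s'\wedge\tau)$, both replaced by the empty set if $\tau<s$. These sets contain $O(t)$ and $E(t)$ for all $t\in[s,s']$ with $t\le\tau$.
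For (ii), use $O(s)$ and $\Gamma_\eps$, both replaced by the empty set if $\tau<t_\eps$. A pair of $\Gamma_\eps$ lies in $O(t_\eps)$ or $E(t_\eps)$, so it contributes a factor $(1+o(1))(q(t_\eps)+pt_\eps)\le2pn^\eps$.
As $q(s)=(1+o(1))q(t)$, a union bound over the intervals completes the proof.
\end{proof}

Root the configurations counted in (T2) and (T3) at $e\cup f$, and mark their other open pairs. There are $j-1$ marked pairs in (T2) and at most $j$ in (T3).
The patterns are thin, by Lemma~\ref{lem:thin}(a) and (b) respectively.
Since $n^{-\eps+o(1)}<\theta^4$, Lemma~\ref{lem:counts}(i) and \eqref{eq:count} show that whp (T2) and (T3) hold at time $\tau$. It remains to treat (T1).

\subsection{Equations for the errors}
Let $W_j$ be the symmetric matrix indexed by $O$, with zero diagonal, whose $(e,g)$ entry is $y^{-j}$ times the number of copies of type $j$ containing $e$ and $g$. For $t<\tau$ its row sums are $O(L^{k-j})$.

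\begin{lemma}\label{lem:equations}
Whp, for all $t\le\tau$, $e\in O(t)$ and $1\le j\le k$,
\[
z_j(e,t)=\int_0^t\big((j+1)z_{j+1}-W_jz_1\big)(e,s)\,ds+O(\theta^2n^{o(1)}).
\]
\end{lemma}
\begin{proof}
We follow $X_j(e)$ until $\tau$ or until $e$ leaves $O$, and we ignore the jump at which $e$ leaves. So only additions of pairs $f\notin C_e\cup\{e\}$ count.

A copy is gained only when it has type $j+1$ and one of its $j+1$ open pairs other than $e$ is added. Each such addition does give a gain, unless the copy is counted by $\Xi_{j+1}(e,e)$. So the rate of gains is $(j+1)X_{j+1}(e)/y+O(\theta^4y^j)$.

A copy of type $j$ with open pairs $e,g_1,\dots,g_j$ is lost when $f\in\bigcup_i(C_{g_i}\cup\{g_i\})$. By \eqref{eq:C} this happens at rate $\sum_i(\sigma+z_1(g_i))+O(\theta^4)$.
Since $(y^{-j})'=j\sigma y^{-j}$, the drift of $X_j(e)/y^j$ is
\[
(j+1)X_{j+1}(e)/y^{j+1}-(W_jz_1)(e)+O(\theta^4L^k).
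\]
Subtracting the derivative of $\binom kjt^{k-j}$ and using $(k-j)\binom kj=(j+1)\binom k{j+1}$ gives the stated integrand.

Adding $f$ gains at most $\theta^4y^j$ copies, by (T2). It loses the copies containing $f$, of which there are none if $j=1$ and at most $\theta^4y^{j-1}$ otherwise, and at most $\Xi_j(e,f)$ others.
So the martingale part of $X_j(e)/y^j$ has jumps $O(\theta^4)$ and predictable quadratic variation at most $\theta^4n^{o(1)}$. Freedman's inequality and a union bound over $e$ and $j$ finish the proof.
\end{proof}

A direct use of Gronwall's inequality here would lose a factor $e^{O(L^k)}=n^{O(1)}$, which is too much. The loss comes from $W_1$ alone, so we examine this matrix next.

\subsection{Mixing along chains}
For $\phi\in\mathbb R^O$ let $\bar\phi_u$ be its mean on $O_u$ and $\bar\phi_\emptyset$ its mean on $O$. Empty means are $0$. Define
\[
(M\phi)(uv):=a\bar\phi_u+a\bar\phi_v+(1-2a)\bar\phi_\emptyset.
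\]
Thus $M=\sum_Za_Z\Pi_Z$, where $\Pi_Z$ is the orthogonal projection onto the multiples of the indicator of $O_Z$.
Similarly $W_1=\sum_ZW^Z$, where $W^Z$ keeps the entries $(e,f)$ with $e\cap f=Z$.

\begin{lemma}\label{lem:mix}
Whp, uniformly in $t<\tau$, we have $\|W_1-\sigma M\|_{2\to2}=o(L^{k-1})$. Moreover, if $t\ge1$, then
\begin{equation}\label{eq:rows}
\sum_fW^Z(e,f)=(1+o(1))a_Z\sigma\qquad\text{for all $Z$ and $e\in O_Z$.}
\end{equation}
\end{lemma}
\begin{proof}
For $t<1$ both $W_1$ and $\sigma M$ are symmetric and non-negative with bounded row sums, so assume $t\ge1$. We use Lemma~\ref{lem:counts}(i) throughout.

A copy rooted at one edge, with another edge marked, is $\eps$-safe by \eqref{eq:gap}. So the sharp bound shows that the sum in \eqref{eq:rows} is at most $(1+o(1))a_ZkDq(pt)^{k-1}/y=(1+o(1))a_Z\sigma$.
The three sums belonging to $e$ add up to $\sigma+O(\theta)$ by (T1), and \eqref{eq:rows} follows.
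A single marked edge rooted at $Z$ is also $\eps$-safe, so
\begin{equation}\label{eq:OZ}
|O_Z|\le(1+o(1))N_Zq,\qquad\text{where }N_\emptyset:=n^2/2,\quad N_{\{u\}}:=n.
\end{equation}

Fix $Z$ with $a_Z>0$ and $O_Z\ne\emptyset$; otherwise $W^Z=a_Z\Pi_Z=0$. Let $P=W^Z/(a_Z\sigma)$, viewed as a matrix on $O_Z$, and fix an even $\ell\ge6/\eps$.
Then $(a_Z\sigma y)^\ell P^\ell(e,f)$ counts the link walks of length $\ell$ from $e$ to $f$ with $e_{i-1}\cap e_i=Z$ for all $i$.

Root such a walk at $e_0=e$ and mark its other open pairs. If the $e_i$ are not distinct, the pattern is flat and has fewer than $\ell$ marked edges. If they are distinct but the walk is not a chain, the pattern is thin by Lemma~\ref{lem:thin}(c).
By \eqref{eq:count}, walks that are not chains therefore contribute $o(1)$ to each row sum of $P^\ell$.

In $K_n$ there are at most $(a_ZkD)^\ell$ chains from $e$ with $e_{i-1}\cap e_i=Z$ for all $i$. By symmetry their last pairs are equidistributed over the $(1+o(1))N_Z$ pairs $f$ with $e\cap f=Z$.
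Root them at $e\cup f$ and mark $e_1,\dots,e_{\ell-1}$. These chains satisfy $e_{i-2}\cap e_i=Z$, so Lemma~\ref{lem:chain} applies. By the sharp bound and \eqref{eq:OZ}, their contribution to $P^\ell(e,f)$ is at most
\[
(1+o(1))\frac{(a_ZkD)^\ell q^{\ell-1}(pt)^{(k-1)\ell}}{N_Z(a_Z\sigma y)^\ell}=\frac{1+o(1)}{N_Zq}\le\frac{1+o(1)}{|O_Z|}.
\]
The row sums of $P^\ell$ are $1+o(1)$, so we conclude that $\sum_f\big|P^\ell(e,f)-1/|O_Z|\big|=o(1)$ for every $e$.
By symmetry $\|P^\ell-\Pi_Z\|_{2\to2}=o(1)$, so all eigenvalues of $P$ but one are $o(1)$.
As $\|P\mathbf1-\mathbf1\|_2=o(\|\mathbf1\|_2)$, the remaining eigenvalue is $1+o(1)$ and its eigenvector makes an angle $o(1)$ with $\mathbf 1$. Hence $\|P-\Pi_Z\|_{2\to2}=o(1)$, uniformly in $Z$.

Finally, each pair lies in three sets $O_Z$. Summing over $Z$ gives $|\langle\phi,(W_1-\sigma M)\phi\rangle|\le o(\sigma)\|\phi\|_2^2$ for all $\phi$.
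\end{proof}

\subsection{Stability}
\begin{proof}[Proof of Theorem~\ref{thm:track}]
Assume the conclusions of Lemmas~\ref{lem:equations} and~\ref{lem:mix}. The rest of the argument is deterministic.
Put $\nu:=30/\eps$ and $\kappa:=L^{k-1}/\nu$. For a family $\phi(t)\in\mathbb R^{O(t)}$, $t\le\tau$, define
\[
\|\phi\|_*:=\sup_{t\le\tau}e^{-\kappa t}\|\phi(t)\|_\nu,\qquad(I\phi)(e,t):=\int_0^t\phi(e,s)\,ds\quad(e\in O(t)),
\]
where $\|\cdot\|_\nu$ is the $\ell^\nu$ norm for counting measure. Since $O(t)$ decreases, $\|I\phi\|_*\le\|\phi\|_*/\kappa$.

Let $t<\tau$. For $j\ge2$ we have $\|W_j\|_{\nu\to\nu}=O(L^{k-j})=o(\kappa)$.
The matrix $W_1-\sigma M$ has norm $o(\kappa)$ on $\ell^2$ and $O(\kappa)$ on $\ell^\infty$, hence $o(\kappa)$ on $\ell^\nu$ by the Riesz--Thorin theorem. Also $\kappa\to\infty$.
Put $\Phi:=\max_j\|z_j\|_*$ and $\phi:=z_1+I(\sigma Mz_1)$. Lemma~\ref{lem:equations} now gives
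\begin{equation}\label{eq:Phi}
\max\{\|\phi\|_*,\|z_2\|_*,\dots,\|z_k\|_*\}\le\theta^2n^{2/\nu+o(1)}+o(\Phi).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\|z_1\|_*=O(\|\phi\|_*).
\end{equation}
Given this, \eqref{eq:Phi} yields $\Phi\le\theta^2n^{2/\nu+o(1)}$. As $e^{\kappa\tau}\le n^{1/\nu}$, we get $|z_j(e,\tau)|\le\theta^2n^{3/\nu+o(1)}=\theta^{3/2}n^{o(1)}<\theta$. This is (T1) at time $\tau$, as required.

To prove \eqref{eq:claim}, define $\psi(t)\in\mathbb R^n$ and $\chi(t)\in\mathbb R$ by $\psi(0)=0$, $\chi(0)=0$ and the linear equations
\[
\psi_u'=a\sigma\big(\bar\phi_u-\psi_u-(Q\psi)_u\big),\qquad
\chi'=-\sigma\chi+(1-2a)\sigma\,(\bar\phi_\emptyset-\bar\Psi_\emptyset).
\]
Here $\Psi(uv):=\psi_u+\psi_v$, and $(Q\psi)_u$ is the mean of $\psi_v$ over $uv\in O(t)$.
On open pairs $(\Psi+\chi)'=\sigma M(\phi-\Psi-\chi)$, because $M\mathbf1=\mathbf1$.
So $\phi-\Psi-\chi$ and $z_1$ both solve $z=\phi-I(\sigma Mz)$. By Gronwall's inequality in the maximum norm, they are equal.

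Let $|\psi|_t:=(\sum_u|O_u(t)|\,|\psi_u|^\nu)^{1/\nu}$. These seminorms decrease with $t$, and Jensen's inequality gives, at time $t$,
\[
|Q\psi|_t\le|\psi|_t,\qquad|(\bar\phi_u)_u|_t\le2\|\phi\|_\nu,\qquad\|\Psi\|_\nu\le2|\psi|_t.
\]
Since $(e^{at^k}\psi_u)'=a\sigma e^{at^k}(\bar\phi_u-(Q\psi)_u)$, the function $G(t):=e^{at^k}|\psi(t)|_t$ satisfies
\[
G(t)\le\int_0^ta\sigma(s)\big(G(s)+2e^{as^k}\|\phi(s)\|_\nu\big)\,ds.
\]
By Gronwall's inequality, $|\psi(t)|_t\le2a\int_0^t\sigma\|\phi\|_\nu$. As $\sigma\le k\nu\kappa$, it follows that $\|\Psi\|_*=O(\|\phi\|_*)$.
The equation for $\chi$ and the monotonicity of $|O(t)|$ give $|O(t)|^{1/\nu}|\chi(t)|\le\int_0^t\sigma\|\phi-\Psi\|_\nu$. So $\|\chi\mathbf1\|_*=O(\|\phi\|_*)$ too, and \eqref{eq:claim} follows.
\end{proof}

\section{The proofs}
We shall use Section~\ref{sec:track} with two parameters $\eps\ll\gamma$. Up to time $t_\gamma$ a thin pattern saves a factor $n^{-\gamma}$. By Lemma~\ref{lem:counts}(ii), allowing arbitrary edges of $G^*\subseteq\Gamma_\eps$ as unmarked edges costs only $n^{O(\eps)}$. This lets us count configurations involving edges that have not yet been added.

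\subsection{The upper bound in Theorem~\ref{thm:main}}
\begin{lemma}\label{lem:overlap}
Fix $\gamma\in(0,1/k)$. Whp the following hold for all $t\le t_\gamma$.
\begin{itemize}
\item[(a)] From each $e_0\in O$ there are at most $n^{-\gamma/2}y$ link walks of length two that are not chains and end in $G^*\setminus\{e_0\}$.
\item[(b)] For all $Z$ and all $J\subseteq G^*\cap O_Z$ with $|J|\le n^{2-\alpha-|Z|-\gamma}$, at most $|J|y/\log n$ link walks of length two are chains with $e_0,e_2\in J$ and $e_0\cap e_2=Z$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix an even $\ell\ge6/\gamma$ and let $\eps=\gamma/(3r\ell)$. Apply Theorem~\ref{thm:track} and Lemma~\ref{lem:counts}(ii) with this $\eps$. As $y\ge n^\gamma$, we may use \eqref{eq:count} with $\gamma$ in place of $\eps$ and with $C=2n^\eps$. For unions of at most $\ell$ copies, $C^{e_K-e_R}=O(n^{\gamma/3})$.

Consider link walks of length $\ell'\in\{2,\ell\}$ from a given $e_0$, with $e_i\in G^*\setminus\{e_{i-2}\}$ for all even $i\ge2$.
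Mark those $e_i$ with $i$ odd that differ from $e_0,\dots,e_{i-1}$. All unmarked pairs other than $e_0$ lie in $\Gamma_\eps$.
The pattern is flat. If $\ell'/2$ pairs are marked and the walk is not a chain, it is thin by Lemma~\ref{lem:thin}(c).
So at most $n^{-\gamma/2}y^{\ell'/2}$ of these walks are not chains. Taking $\ell'=2$ proves (a).

For (b), let $P$ be the symmetric matrix on $J$ that counts the chains in question by their ends. If (b) fails, $P$ has an eigenvalue exceeding $y/\log n$, so some row sum of $P^{\ell/2}$ exceeds $(y/\log n)^{\ell/2}$.
This row sum counts walks of length $\ell$ as above. By Lemma~\ref{lem:chain} and \eqref{eq:count}, at most $n^{\gamma/3+o(1)-(2-\alpha-|Z|)}y^{\ell/2}$ of them are chains ending at any given pair of $J$.
So the row sum is at most $2n^{-\gamma/2}y^{\ell/2}$, a contradiction.
\end{proof}

Part (b) says nothing about very large stars, so these need separate treatment.
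Call $(F,U)$ \emph{admissible} if $F$ is a set of at most $n^{2-\alpha-\gamma}$ pairs, $U$ is a vertex set containing no pair of $F$, and every vertex outside $U$ lies in at most $n^{1-\alpha-\gamma}$ pairs of $F$.
Put $a_e:=a$ if $e$ meets $U$, and $a_e:=0$ otherwise.

\begin{lemma}\label{lem:large}
Fix $\gamma\in(0,1/k)$. There is an event $\cH$, holding whp, such that for all admissible $(F,U)$,
\[
\PP[\{F\subseteq G^*\}\cap\cH]\le\prod_{e\in F}n^{3\gamma}p^{1-a_e}.
\]
\end{lemma}
\begin{proof}
Let $\cH$ be the event that the conclusions of Lemma~\ref{lem:overlap} hold, together with those of Theorem~\ref{thm:track} and Lemma~\ref{lem:mix} for the parameter $\gamma$.
Suppose that $\cH$ holds and $F\subseteq G^*$. Let $t<t_\gamma$ and $J\subseteq F\cap O(t)$.

For $e\in J$ obtain $C'_e$ from $C_e$ by deleting the pairs that meet $e\cap U$. By (T1), \eqref{eq:C} and \eqref{eq:rows},
\[
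|C'_e|\ge y\big((1-a_e)\sigma-\gamma L^{k-1}/2\big).
\]
(For $t<1$ the right side is negative.)
A pair $g\in C'_e\cap C'_f$, with $e\ne f$ in $J$, gives a link walk from $e$ through $g$ to $f$. If this is a chain and $e\cap f=\{u\}$, then $u\in g$, so $u\notin U$.
Apply Lemma~\ref{lem:overlap}(a), and apply (b) to $J$ with $Z=\emptyset$ and to $J\cap O_u$ with $Z=\{u\}$ for each $u\notin U$. This gives $\sum_{e\ne f}|C'_e\cap C'_f|=o(|J|y)$.
Hence \eqref{eq:closers} holds for $S=F$ with $\lambda_e=(1-a_e)\sigma-\gamma L^{k-1}$.

Let $\zeta$ be the minimum of $t_\gamma$ and the infimum of the times at which \eqref{eq:closers} fails for these $S$ and $\lambda_e$. We have shown that the event in the lemma implies $\zeta=t_\gamma$. It also implies $F\subseteq O(t_\gamma)\cup E(t_\gamma)$.
On $[0,t_\gamma]$ we have $q_e\le n^\gamma q^{1-a_e}$ and $q\ge p$. So
\[
q_e(t_\gamma)+\int_0^{t_\gamma}q_e/y\le(n^{2\gamma}+Ln^\gamma)p^{1-a_e}\le n^{3\gamma}p^{1-a_e},
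\]
and Lemma~\ref{lem:survive} completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Fix $c>c'>c(d)$, noting that $c(d)>1$. Choose $\gamma\in(0,1/k)$ with $c'(\alpha-d-5\gamma)>1-d$.

Suppose that some non-empty $A$ of size $s\le n^d$ has $e(A)\ge cs$, and take $A$ minimal. Choose $\lceil cs\rceil$ edges inside $A$, and let $U$ be the set of vertices lying in more than $n^{1-\alpha-\gamma}$ of them. Then
\begin{equation}\label{eq:U}
|U|\le4cs\,n^{-(1-\alpha-\gamma)}=o(s),
\end{equation}
and minimality gives $e(U)\le c|U|=o(s)$. Deleting the chosen edges inside $U$ leaves $F\subseteq G^*$ with $(F,U)$ admissible and $c's\le|F|\le\lceil cs\rceil$.

For fixed $A$ and $U$, \eqref{eq:a} and \eqref{eq:U} give
\[
\sum_{e\in\binom A2}p^{1-a_e}\le s^2p+s|U|p^{1-a}=O(s^2pn^\gamma).
\]
So the bounds of Lemma~\ref{lem:large}, summed over all $F\subseteq\binom A2$ of a given size $m\ge c's$, total at most
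\[
\frac{O(s^2pn^{4\gamma})^m}{m!}\le(sn^{-\alpha+5\gamma})^{c's}.
\]
There are at most $(3n/s)^s$ choices for $A$, at most $2^s$ for $U$, and at most $2cs$ for $m$. Hence the probability that $\cH$ holds and such an $A$ exists is at most
\[
\sum_{1\le s\le n^d}2cs\Big(\frac{6n}{s}\,(sn^{-\alpha+5\gamma})^{c'}\Big)^s\le\sum_{s\ge1}2cs\big(6n^{1-d-c'(\alpha-d-5\gamma)}\big)^s=o(1).\qedhere
\]
\end{proof}

\subsection{The lower bound in Theorem~\ref{thm:main}}
For any $p_0\in(0,1)$, the pairs born by a suitable time form a binomial random graph $G_0\sim G(n,p_0)$. Every edge of $G_0$ that lies in no copy inside $G_0$ belongs to $G^*$.
We find a dense set of such edges by planting and resampling, as in the proof of the spread lemma by Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Fix a rational $c$ with $1<c<c(d)$, and $\xi>0$.
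Ruci\'nski and Vince~\cite{RV} showed that whenever $1\le v-1\le e\le\binom v2$, some graph with $v$ vertices and $e$ edges has maximum density $e/v$. So there is a graph $F_0$ with $m(F_0)=e_{F_0}/v_{F_0}=c$.

Let $b=\lfloor n^d/v_{F_0}\rfloor$. Choose disjoint $b$-sets $V_i\subseteq[n]$, $i\in V(F_0)$, uniformly at random. Let $F$ consist of independent uniform perfect matchings between $V_i$ and $V_j$, one for each edge $ij$ of $F_0$.
Then $F$ has $m:=be_{F_0}$ edges on $m/c\le n^d$ vertices.
Also $m(F)=c$, since a set with $x_i$ vertices in $V_i$ spans at most
\[
\sum_{ij\in F_0}\min\{x_i,x_j\}=\sum_{l\ge1}e_{F_0[\{i:x_i\ge l\}]}\le c\sum_i x_i
\]
edges.
Let $S\subseteq K_n$ have no isolated vertices. Summing over the assignments of its vertices to the classes, and using $b(b-1)\cdots(b-x+1)\ge(b/3)^x$ for $x\le b$, we get
\begin{equation}\label{eq:lift}
\PP[S\subseteq F]\le(2v_{F_0}b/n)^{v_S}(3/b)^{e_S}.
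\end{equation}
This probability vanishes unless $v_S\ge e_S/c$. So it is at most $\pi^{e_S}$ for some $\pi=\Theta(n^{-d-(1-d)/c})$. Since $c<c(d)$, we have $\pi=pn^{-\Omega(1)}$. Put $p_0=\sqrt{\pi p}$.

Take $F$ independent of $G_0$ and let $G_1=G_0\cup F$. Given $G_0$ and $F$, sample $F'$ from the conditional law of $F$ given $G_1$. Then $(F',G_1)$ has the same law as $(F,G_1)$.
The likelihood ratio of $G_1$ with respect to $G(n,p_0)$ is $\Lambda(G_1)=p_0^{-m}\sum_{F''\subseteq G_1}\PP[F=F'']$, so $\PP[\Lambda(G_1)\le1/n]\le1/n$.
The graph $F'$ takes a value $F''\subseteq G_1$ with conditional probability $p_0^{-m}\PP[F=F'']/\Lambda(G_1)$. Averaging over $G_0$ gives
\[
\PP[|F\cap F'|\ge\xi m]\le\frac1n+n\,\EE\sum_{F'':|F''\cap F|\ge\xi m}\PP[F=F'']\,p_0^{-|F''\cap F|}\le\frac1n+n2^m(\pi/p_0)^{\xi m}=o(1),
\]
where $|\cdot|$ counts edges and we grouped the $F''$ by their intersection with $F$.

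A non-empty set of edges of a copy forms a graph $S$ with $v_S-2\ge\alpha(e_S-1)$, so \eqref{eq:lift} gives $\PP[S\subseteq F]=O(bn^{-2}(pb^{\alpha-1})^{e_S-1})$.
There are $O(n^2p^{-k})$ copies in $K_n$. Hence the expected number of edges of $F$ that lie in a copy inside $G_1$ is
\[
O(b)\max_{1\le i\le r}(b^{\alpha-1})^{i-1}(p_0/p)^{r-i}=o(m).
\]
The same holds for $F'$. So whp at least $(1-2\xi)m$ edges of $F'$ lie in $G_0$ and in no copy inside $G_0$. The vertex set $A$ of $F'$ then has $e(A)\ge(1-2\xi)c|A|$. Let $c\uparrow c(d)$ and $\xi\downarrow0$.
\end{proof}

\subsection{The degrees}
Fix $\gamma\in(0,1/k)$, put $T:=t_\gamma$, and apply Theorem~\ref{thm:track} with parameter $\gamma$, so that $\theta=n^{-\gamma/5}$.
Before $\tau$, each open pair leaves $O$ at rate $\sigma+O(\theta)$. Hence $|O_v|/(nq)$, stopped if it reaches $2$, has drift $O(\theta)$ and jumps $O(L^k/(np))$.
By Freedman's inequality it whp stays $1+o(1)$, for all $v$. The degree of $v$ then grows at rate $|O_v|/y=(1+o(1))np$. A second application shows that whp
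\begin{equation}\label{eq:deg}
\deg_{E(t)}(v)=np\,(t+o(L))\qquad\text{for all $v$ and all $t\le T$.}
\end{equation}
Since $pT=((1-\gamma/\alpha)^{1/k}+o(1))\rho$ and $\gamma$ is arbitrary, this is the lower bound in Theorem~\ref{thm:degrees}.

For the upper bound let $S$ be a set of pairs at a vertex $v$. An \emph{$(S,j)$-copy} is a copy through $v$ whose pairs at $v$ lie in $S$, and whose other pairs lie in $E$ except for exactly $j$ open ones, its \emph{free} pairs.

\begin{lemma}\label{lem:star}
Whp the following hold for all $t\le T$, all $j\ge1$, all $v$, and all sets $S\subseteq G^*$ of at most $3npL$ pairs at $v$.
\begin{itemize}
\item[(S1)] There are at most $n^{\gamma/10}np\,y^j$ $(S,j)$-copies.
\item[(S2)] Each open $f\not\ni v$ lies in at most $n^{-\gamma/2}y^j$ copies that are $(S,j)$- or $(S,j+1)$-copies.
\item[(S3)] For each open $f$, at most $n^{-\gamma/2}y^j$ $(S,j)$-copies $h$ have a free pair joined to $f$ by a link other than $h$.
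\item[(S4)] At most $n^{-\gamma/2}np\,y^j$ $(S,j)$-copies $h$ share a free pair and a third vertex with another copy contained in $h\cup S\cup E$.
\end{itemize}
\end{lemma}
\begin{proof}
As in Lemma~\ref{lem:overlap}, use Lemma~\ref{lem:counts}(ii), now with $\eps=\gamma/(40r)$, and \eqref{eq:count} with $\gamma$. For unions of two copies, $C^{e_K-e_R}=O(n^{\gamma/20})$.
Mark the free pairs outside the root. All other pairs outside the root lie in $S\cup E\subseteq\Gamma_\eps$.

For (S1) and (S4), root at a pair of $S$ in the $(S,j)$-copy and sum over this pair. The patterns are flat, and for (S4) they are thin by Lemma~\ref{lem:thin}(b).
For (S2) and (S3), the root consists of $f$ and $v$.
In (S2), the $(S,j)$-copies give flat patterns with $j-1$ marked edges, and the $(S,j+1)$-copies give thin patterns with $j$ marked edges by Lemma~\ref{lem:thin}(a).
In (S3), apply Lemma~\ref{lem:thin}(b) with the link as the first copy and $v$ as the extra vertex of the second.
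\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:degrees}]
Fix $\xi\in(0,1)$. Choose $\gamma$ and $1/m$, with $m$ an integer, sufficiently small in terms of $\xi$ and $H$. Put $T_i=iT/m$.
It suffices to show that whp all degrees in $G^*$ are less than $(1+\xi)npT$.

A \emph{schedule} consists of a vertex $v$ and disjoint sets $S_1,\dots,S_m,S_\infty$ of pairs at $v$ with
\[
|S_i|=(1/m+o(1))npT\quad(i\le m),\qquad|S_\infty|=(\xi+o(1))npT,
\]
where the error terms are fixed large enough to cover that in \eqref{eq:deg}. Let $S$ be the union of these sets.
Let $\cB$ be the event that, for each $i\le m$, all pairs of $S_i$ are born in $(T_{i-1},T_i]$, and that no pair of $S_\infty$ is born by time $T$.
Let $\zeta$ be the minimum of $T$ and the infimum of the times at which one of the following happens:
\begin{itemize}
\item (T1) fails, or one of (S1)--(S4) fails for $S$;
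\item a pair at $v$ outside $S$ is added;
\item $E(t)\cup S$ contains a copy.
\end{itemize}
Suppose that (T1), \eqref{eq:deg} and the conclusion of Lemma~\ref{lem:star} hold up to time $T$, and that $v$ has final degree at least $(1+\xi)npT$. Then the first $\lceil(1+\xi)npT\rceil$ edges at $v$ form a schedule for which $\cB$ holds and $\zeta=T$.
So it suffices to show that the sum of $\PP[\cB,\,\zeta=T]$ over all schedules is $o(1)$.

We have $\PP[\cB]\le\prod_{i\le m}(Lp/q(T_i))^{|S_i|}$. Also $\binom n{|S_i|}\le O(1/(Lp))^{|S_i|}$ and $\binom n{|S_\infty|}\le p^{-|S_\infty|}$, where $\log(1/p)=T^k+\gamma\log n$. Therefore
\begin{equation}\label{eq:entropy}
\sum_{\text{schedules}}\PP[\cB]\le\exp\Big(npT^r\big(\tfrac1r+\xi+O_H(\gamma+1/m)\big)\Big),
\end{equation}
where the constant in $O_H$ depends only on $H$.

Now fix a schedule, and condition on birth times of all pairs at $v$ that satisfy $\cB$. We bound from below the rate at which a copy appears in $E\cup S$.
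Fix $x\in V(H)$ and $i\le m$, and put $r_x=r-d_x\ge1$.
Consider the injections $V(H)\to[n]$ that send $x$ to $v$ and send the edges at $x$ into $S$, but not all into $S_1\cup\dots\cup S_i$. Their number is $\Lambda y(0)^{r_x}$, where
\[
\Lambda=\Lambda_{x,i}=(1+o(1))\frac{\aut(H)}{2r}\,np\,\big(((1+\xi)T)^{d_x}-T_i^{d_x}\big)\ge np.
\]
Let $\Lambda y^jY_j(t)$ be the number of these injections whose image is an $(S,j)$-copy at time $t$. Thus $Y_{r_x}(0)=1$ and all other $Y_j(0)$ vanish.
We follow the $Y_j$ up to time $T_i\wedge\zeta$. Each image contains a pair at $v$ born after $T_i$. So the image itself is never a link that joins a free pair to a pair added by time $T_i$.

At most $|S|$ pairs at $v$ are added. By (S3) they change $Y_j$ by $O(Ln^{-\gamma/2})$ in total.
The other open pairs are still added at rate $1/y$.
Adding a free pair of an $(S,j+1)$-copy turns it into an $(S,j)$-copy, unless the copy is counted in (S4).
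By (T1), an $(S,j)$-copy is lost at rate at most $j(\sigma+2\theta)$.
Using (S1), we see that apart from the additions at $v$ the drift of $Y_j$ is at least
\[
(j+1)Y_{j+1}-O(n^{-\gamma/2})-2j\theta Y_j\ge(j+1)Y_{j+1}-O(n^{-\gamma/10}).
\]
By (S2) and (S3) the jumps are $O(n^{-\gamma/2}/(np))$. By (S1) the predictable quadratic variation is then at most $n^{-2\gamma/5+o(1)}/(np)$.
So the martingale part stays below $n^{-\gamma/10}$ in absolute value, except with probability at most $\exp(-np\,n^{\gamma/6})$.
This is negligible even after summing over $x,i,j$ and all $\exp(O(npL\log n))$ schedules.
Outside these exceptional events, downward induction on $j$ gives $Y_j(t)\ge\binom{r_x}jt^{r_x-j}-n^{-\gamma/10+o(1)}$. In particular,
\begin{equation}\label{eq:Y1}
Y_1(t)\ge r_xt^{r_x-1}-o(1)\qquad\text{for }t<T_i\wedge\zeta.
\end{equation}

Adding the free pair of an $(S,1)$-copy creates a copy in $E\cup S$. Two such copies with the same free pair also share $v$, so by (S4) all but $o(npy)$ of them have distinct free pairs. Each copy arises from at most $\aut(H)$ injections in total over all $x$.
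Thus, for $t\in(T_{i-1},T_i)$ with $t<\zeta$, a copy appears in $E\cup S$ at rate at least
\[
\frac1{\aut(H)}\sum_x\Lambda_{x,i}\big(r_xt^{r_x-1}-o(1)\big)-o(np),
\]
provided \eqref{eq:Y1} holds for all $x$ and $i$. Up to an error $O_H(npT^r/m)$, the integral of this over $[0,T]$ is
\begin{align*}
\frac{np}{2r}\sum_x\int_0^T\big(((1+\xi)T)^{d_x}-t^{d_x}\big)r_xt^{r_x-1}\,dt
&=\frac{npT^r}{2r}\sum_x\Big((1+\xi)^{d_x}-1+\frac{d_x}r\Big)\\
&\ge npT^r\Big(\frac1r+\xi+\frac{\xi^2}2\Big),
\end{align*}
where we used $d_x\ge2$ and $\sum_xd_x=2r$.
So the conditional probability that $\zeta=T$ and no exceptional event occurs is at most
\[
\exp\Big(-npT^r\big(\tfrac1r+\xi+\tfrac{\xi^2}2-O_H(1/m)\big)\Big).
\]
Multiplying by \eqref{eq:entropy} gives at most $\exp(-npT^r\xi^2/4)=o(1)$, by the choice of $\gamma$ and $m$.
\end{proof}

\end{document}
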